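\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[The Shapiro conjecture for entire functions]{Wronskians of $\mathcal{A}$-entire functions and the Shapiro conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the theorem of Mukhin, Tarasov and Varchenko (the B.\ and M.\ Shapiro conjecture) from polynomials to entire functions, under an optimal growth condition. If the quotients of $n$ linearly independent entire functions have characteristic $o(r)$ and their Wronskian has only real zeros, then, up to a common zero-free factor, their span has a basis of real functions (Theorem \ref{thm:main}). In particular, a meromorphic function of characteristic $o(r)$ with only real critical points maps the real line into a circle. Both statements fail for characteristic $O(r)$. The main step is an inequality, independent of the degree, which bounds the imaginary parts of the coefficients of a linear differential operator by the sum that defines Levin's class $\mathcal{A}$. The inequality also holds for $\mathcal{A}$-entire functions of Laguerre-P\'olya type, which may have order two.
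\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:intro}

The connection between linear differential operators and the reality of zeros goes back to Hermite and Laguerre. By the Hermite-Poulain theorem, if $P$ is a real polynomial with only real zeros, then $P(d/dz)$ preserves the class of such polynomials. P\'olya and Schur \cite{PS} found the diagonal operators with this property, and Borcea and Br\"and\'en \cite{BB} found all linear ones.

A second group of results runs in the opposite direction. One assumes that some linear expression has only real zeros and asks what this forces. Thus a real entire function $f$ for which $ff''$ has only real zeros belongs to the Laguerre-P\'olya class, by Sheil-Small \cite{SS} and Bergweiler, Eremenko and Langley \cite{BEL}. Huang and Ng \cite{HN} considered combinations of $\mathcal{A}$-entire functions of large growth, with coefficients of characteristic $o(r)$. Under an independence assumption they showed that such a combination is $\mathcal{A}$-entire only if it has a single term, and they deduced rigidity theorems for $q$-difference, difference and differential operators. Their tool is value distribution in a half-plane, where the functions of characteristic $o(r)$ are error terms. This paper is about those functions. We show that for them, too, real zeros force rigidity, but of a different kind: the operator has to be real.

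We first fix some notation. Throughout, $n\ge2$ and $f_1,\dots,f_n$ are linearly independent entire functions. We write $V$ for their complex span and $W=W(f_1,\dots,f_n)=\det(f_j^{(k-1)})$ for their Wronskian. Then $V$ is the kernel of the operator
\begin{equation}\label{eq:L}
L_Vy:=\frac{W(f_1,\dots,f_n,y)}{W}=y^{(n)}+a_1y^{(n-1)}+\dots+a_ny .
\end{equation}
Here $a_1=-W'/W$, and the singular points of $L_V$ are the zeros of $W$. Note that $f''=W(1,z,f)$, and that $P(d/dz)$ is of the form \eqref{eq:L} when $P$ is monic. For Nevanlinna's functions $T$, $m$, $N$ and $n$ we refer to \cite{Hay}.

\begin{definition}
An entire function is {\it $\mathcal{A}$-entire}, or of {\it class $\mathcal{A}$}, if its nonzero zeros $\zeta$ satisfy $\sum|\im(1/\zeta)|<\infty$ (see \cite[Chapter V]{Lev}). As in \cite{HN}, $\mathcal{M}_1$ is the field of meromorphic functions $u$ with $T(r,u)=o(r)$. A function is {\it real} if it equals $f^*(z):=\overline{f(\bar z)}$, and the space $V$ is {\it real} if it has a basis of real functions.
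\end{definition}

The space $V$ is real if and only if all the $a_k$ are real. Indeed, if they are, then $f\in V$ implies $L_Vf^*=0$, so that $f^*\in V$. The following statement was conjectured by B.\ and M.\ Shapiro.

\begin{theorem}[Eremenko-Gabrielov \cite{EG} for $n=2$; Mukhin-Tarasov-Varchenko \cite{MTV1}]\label{thm:MTV}
If $f_1,\dots,f_n$ are polynomials and $W$ has only real zeros, then $V$ is real.
\end{theorem}

Other proofs are due to Levinson and Purbhoo \cite{LP} and to Karp and Purbhoo \cite{KP}. The latter also proved Eremenko's conjecture \cite{Ere} that $V$ is then disconjugate between consecutive zeros of $W$. Theorem \ref{thm:MTV} was extended to functions $e^{h_jz}p_j(z)$, with $h_j$ real and $p_j$ polynomials, in \cite{MTV3} (see also \cite{KMT}). In all these results $W$ has finitely many zeros, so that the problem is one of algebraic geometry. Wronskians of general entire functions were recently studied by Eremenko and Zhang \cite{EZ}, who relate the growth of $V$ to the number of zeros of $W$. We know of no earlier version of Theorem \ref{thm:MTV} in which $W$ may have infinitely many zeros, even for $n=2$. Our main result is the following.

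\begin{theorem}\label{thm:main}
Suppose that there are real numbers $h_j$ such that $e^{-h_jz}f_j/f_1\in\mathcal{M}_1$ for $j=1,\dots,n$. If $W$ has only real zeros, then there is an entire function $g$ such that $e^gV$ is real. Moreover, a nonzero real function in $e^gV$ changes sign at most $n-1$ times on any interval which contains no zero of $W$.
\end{theorem}

\begin{remark}
For no $n$ and no $\varepsilon>0$ can the bound $o(r)$ be relaxed to $\varepsilon r+o(r)$. Take a small number $c\notin\R\cup i\R$, and let $V$ be spanned by $1,z,\dots,z^{n-2}$ and $e^{cz}$. Then $W$ has no zeros and $T(r,e^{cz})=|c|r/\pi$. If $n=2$, no space $e^gV$ is real, because $e^{cz}$ maps $\R$ onto a logarithmic spiral. If $n\ge3$ and $e^gV$ is real, then $V^*=\varphi V$ with $\varphi$ zero-free. From $\varphi,z\varphi\in V^*$ we see that $\varphi$ is constant, which is impossible since $e^{\bar cz}\notin V$.
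\end{remark}

\subsection{Critical points and linear differential operators}

By the critical points of a meromorphic function we mean the zeros of its derivative and its multiple poles. The case $n=2$ of Theorem \ref{thm:main} is a transcendental form of the theorem of Eremenko and Gabrielov.

\begin{corollary}\label{cor:crit}
Let $F$ be a non-constant meromorphic function with $T(r,F)=o(r)$, all of whose critical points are real. Then $\ell\circ F$ is real for some M\"obius transformation $\ell$. In particular, $F$ maps $\R$ into a circle of the Riemann sphere. Moreover, $F$ is injective on each open interval free of critical points.
\end{corollary}

In terms of operators we obtain

\begin{corollary}\label{cor:ode}
Let $Ly=y^{(n)}+a_1y^{(n-1)}+\dots+a_ny$, where the $a_k$ are meromorphic and have only real poles. Suppose that $Ly=0$ has a fundamental system $e^{h_jz}u_j$, with $h_j\in\R$ and $u_j$ entire in $\mathcal{M}_1$. Then all the $a_k$ are real.
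\end{corollary}

This applies to all fundamental systems of order less than one, and to those taken from the $A$-type I class of \cite{HN}.

\subsection{Wronskians of $\mathcal{A}$-entire functions}

We now allow $W$ to have non-real zeros, and we allow growth up to order two. Let $\mathcal{L}$ be the class of functions
\begin{equation}\label{eq:classL}
f(z)=cz^le^{-\alpha z^2+\beta z}\prod_k\Big(1-\frac z{b_k}\Big)e^{z\re(1/b_k)},
\end{equation}
where $c\in\C\setminus\{0\}$, $l$ is a non-negative integer, $\alpha\ge0$, $\beta\in\R$, and
\[
\sum_k|b_k|^{-2}<\infty,\qquad\sum_k|\im(1/b_k)|<\infty .
\]
It contains the nonzero polynomials and the Laguerre-P\'olya class. Every function of the class $\mathcal{LP}(A)$ of \cite{HN} belongs to $\mathcal{L}$ after multiplication by a suitable $e^{i\gamma z}$ with $\gamma\in\R$. For real $x$ with $W(x)\ne0$ put
\[
\delta(x):=\sum_{W(\zeta)=0}\Big|\im\frac1{x-\zeta}\Big|,\qquad
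\mu(x):=|a_1(x)|+|a_1'(x)|^{1/2}+|a_2(x)|^{1/2},
\]
where zeros are counted with multiplicity. Thus $\delta(x)$ is finite exactly when $W\in\mathcal{A}$, and vanishes exactly when $W$ has only real zeros.

\begin{theorem}\label{thm:A}
Let $f_1,\dots,f_n\in\mathcal{L}$. Then $W\in\mathcal{A}$, and the limits
\[
\tau_\pm:=\lim\frac1y\log\Big|\frac{f_1\cdots f_n}{W}(\pm iy)\Big|,
\]
taken as $y\to+\infty$ outside a set of finite logarithmic measure, exist and lie in $[0,\infty)$. Put $\tau=(\tau_++\tau_-)/2$. There is a constant $C_n$, depending only on $n$, such that
\begin{equation}\label{eq:ineq}
|\im a_k(x)|\le C_n\big(\delta(x)+\tau\big)\big(\delta(x)+\tau+\mu(x)\big)^{k-1}
\end{equation}
for $1\le k\le n$ and all real $x$ with $W(x)\ne0$. If $\tau=0$ and $W$ has only real zeros, then $V$ is real, and a nonzero real function in $V$ changes sign at most $n-1$ times on any interval which contains no zero of $W$.
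\end{theorem}

For polynomials $\tau=0$, and \eqref{eq:ineq} is a stable form of Theorem \ref{thm:MTV} in which the degrees do not appear. We also have $\tau=0$ when the Gaussian factors are distinct, which is the situation of \cite{HN}.

\begin{corollary}\label{cor:gauss}
Let $f_1,\dots,f_n\in\mathcal{L}$ have mutually distinct exponents $\alpha$ in \eqref{eq:classL}. If some $f_j$ is not a constant multiple of a real function, then $W$ has a non-real zero.
\end{corollary}

\begin{remark}
The term $\tau$ cannot be omitted. Let $\kappa=\frac12+i$ and
\[
f_1=z\cos z-\kappa\sin z,\qquad f_2=z\sin z+\kappa\cos z .
\]
These functions are odd and even respectively, have order one, and have their zeros in a horizontal strip. Hence they belong to $\mathcal{L}$. We have $W=z^2-\kappa(1-\kappa)=z^2-5/4$, but $f_1^*\notin V$. Here $\tau=2$.
\end{remark}

\begin{remark}
The starting point of the proofs is the discovery of Mukhin, Tarasov and Varchenko that, for polynomials, the $a_k(x)$ are eigenvalues of Hamiltonians of the Gaudin model, which are self-adjoint when the zeros of $W$ are real. The norms of these operators are controlled by $\sum|x-\zeta|^{-1}$, and for our functions this sum diverges in general. We therefore estimate the operators only on the relevant eigenvector, using the quadratic Hamiltonian as a Laplacian. That device is modelled on Nelson's estimates for unitary representations \cite{Nel}. We have not obtained analogous results for difference or $q$-difference Wronskians.
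\end{remark}

Sect.\ \ref{sec:lem} lists the results that we quote. In Sect.\ \ref{sec:poly} we prove \eqref{eq:ineq} for polynomials and draw its consequences for limits of polynomials. Theorems \ref{thm:main} and \ref{thm:A} are proved in Sects.\ \ref{sec:main} and \ref{sec:A}, and the corollaries in Sect.\ \ref{sec:cor}.

\section{Some Lemmata}\label{sec:lem}

Let $\mathcal{H}=(\C^n)^{\otimes m}$, with its standard inner product. The symmetric group $S_m$ acts unitarily on $\mathcal{H}$ by permuting the factors. For $I\subset\{1,\dots,m\}$ let $S_I$ be the group of permutations of $I$. For $u\in\C^m$ define
\[
B_k(u):=\sum_{|I|=k}\Big(\prod_{i\in I}u_i\Big)\sum_{\pi\in S_I}\sgn(\pi)\,\pi,\qquad 1\le k\le n .
\]
These operators are self-adjoint when $u\in\R^m$.

\begin{lemma}[\cite{MTV2,MTV4}; see {\cite[Theorem 1.3]{KP}}]\label{lem:gaudin}
Let $\zeta_1,\dots,\zeta_m$ be complex numbers, not necessarily distinct, and put $w(z)=\big(1/(z-\zeta_i)\big)_{i=1}^m$. The operators $B_k(w(z))$, for all $k$ and $z$, commute with each other. For rational functions $a_1,\dots,a_n$ the following are equivalent:
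\begin{enumerate}
\item they are the coefficients in \eqref{eq:L} for an $n$-dimensional space of polynomials whose Wronskian is a constant multiple of $\prod_i(z-\zeta_i)$;
\item there is a unit vector $\psi\in\mathcal{H}$ such that $B_k(w(z))\psi=(-1)^ka_k(z)\psi$ for all $k$ and $z$.
\end{enumerate}
\end{lemma}

In the notation of \cite{KP}, with $z_i=-\zeta_i$, the operator $B_k(w(z))\prod_i(z-\zeta_i)$ is $\beta^{(1^k)}(z)$. The result is stated there for each Specht module. The Specht modules occurring in $\mathcal{H}$ are those with at most $n$ rows, and they correspond to the Schubert cells of $n$-dimensional spaces.

\begin{lemma}[\cite{KP}]\label{lem:disc}
Let $V$ be a real $n$-dimensional space of polynomials whose Wronskian has only real zeros. Then a nonzero real element of $V$ has at most $n-1$ zeros in any interval which contains no zero of the Wronskian.
\end{lemma}

Next we need the theorems of R.\ Nevanlinna and Hayman on bounded functions in a half-plane. For $d\in\R$ and $\im z>d$, let $\omega_z$ be the harmonic measure of the half-plane $\{\im\zeta>d\}$ at $z$. Its Green function, extended by zero, is
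\[
\Gamma(z,\zeta)=\frac12\log\Big(1+\frac{4(\im z-d)(\im\zeta-d)^+}{|z-\zeta|^2}\Big).
\]

\begin{lemma}[{\cite[Lectures 14 and 15]{Lev2}}]\label{lem:half}
Let $\Phi\not\equiv0$ be bounded and holomorphic on the closed half-plane $\{\im z\ge d\}$. Then there is a number $\sigma\ge0$ such that
\[
\log|\Phi(z)|=\int\log|\Phi|\,d\omega_z-\sum_{\Phi(\zeta)=0}\Gamma(z,\zeta)-\sigma(\im z-d),\qquad\im z>d .
\]
Moreover, $\log|\Phi(iy)|=-\sigma y+o(y)$ as $y\to+\infty$ outside a set of finite logarithmic measure. A Blaschke product in the upper half-plane satisfies the last relation with $\sigma=0$.
\end{lemma}

Finally, we use the following case of Borel's lemma.

\begin{lemma}[see {\cite[Lemma 2.3]{HN}}]\label{lem:borel}
Let $\alpha_1,\dots,\alpha_n$ be distinct numbers, and let $v_j$ be entire with $T(r,v_j)=o(r^2)$. If $\sum_jv_je^{-\alpha_jz^2}\equiv0$, then all $v_j\equiv0$.
\end{lemma}

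\section{Proof of Theorem \ref{thm:A} for polynomials and their limits}\label{sec:poly}

\subsection{An estimate independent of the number of zeros}

Products and powers of vectors in $\C^m$ are taken coordinatewise, and $\|u\|_1$, $\|u\|_2$ are the usual $\ell^1$ and $\ell^2$ norms. Let $e_{ab}^{(i)}$ be the matrix unit $e_{ab}$ acting on the $i$-th factor of $\mathcal{H}$. Put
\[
E_{ab}(u):=\sum_{i=1}^mu_ie^{(i)}_{ab},\qquad\Omega(u):=\sum_{a,b=1}^nE_{ab}(u)E_{ba}(u).
\]
Then $\|E_{ab}(u)\|\le\|u\|_1$, $E_{ab}(u)^*=E_{ba}(\bar u)$, and
\begin{equation}\label{eq:comm}
[E_{ab}(u),E_{cd}(v)]=\mathbf{1}_{b=c}\,E_{ad}(uv)-\mathbf{1}_{a=d}\,E_{cb}(uv).
\end{equation}
The sum $\sum_{a,b}e^{(i)}_{ab}e^{(j)}_{ba}$ is the transposition of the factors $i$ and $j$ if $i\ne j$, and is $n$ times the identity if $i=j$. Comparing with the definition of $B_2$, we get
\begin{equation}\label{eq:Omega}
\Omega(u)=\Big(\sum_iu_i\Big)^2+(n-1)\sum_iu_i^2-2B_2(u).
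\end{equation}

We claim that $B_k(u)$ is a linear combination, with coefficients independent of $m$ and $u$, of the products
\begin{equation}\label{eq:prod}
E_{a_1b_1}(u^{j_1})\cdots E_{a_lb_l}(u^{j_l}),\qquad j_1,\dots,j_l\ge1,\quad j_1+\dots+j_l=k .
\end{equation}
To see this, let $\sum'$ denote summation over mutually distinct indices. Then
\[
k!\,B_k(u)=\sum_{\pi\in S_k}\sgn(\pi)\sum_{c_1,\dots,c_k=1}^n\ \sideset{}{'}\sum_{i_1,\dots,i_k}\ \prod_{q=1}^ku_{i_q}e^{(i_q)}_{c_{\pi(q)}c_q}.
\]
Consider any sum $\sum'\prod_{q=1}^lu_{i_q}^{j_q}e^{(i_q)}_{a_qb_q}$ of length $l$. It equals $E_{a_1b_1}(u^{j_1})$ times the sum of length $l-1$ formed with the remaining factors, minus the terms in which $i_1$ coincides with some other $i_q$. For each $q$ these terms are zero or form a sum of the same kind of length $l-1$, with $j_q$ replaced by $j_1+j_q$. The claim follows by induction on $l$.

\begin{lemma}\label{lem:key}
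Let $K>0$, $w\in\C^m$ and $s\in\R^m$ satisfy $\|w\|_2\le K$ and $\|w-s\|_1\le K$. Let $\psi$ be a unit vector with $\Omega(w)\psi=\lambda\psi$, where $|\lambda|\le K^2$. Then
\[
\big\|\big(B_k(w)-B_k(s)\big)\psi\big\|\le CK^{k-1}\|w-s\|_1,\qquad1\le k\le n,
\]
where $C$ depends only on $n$.
\end{lemma}

\begin{proof}
By homogeneity we may take $K=1$. Put $t=w-s$. Then $\|t\|_1\le1$ and $\|s\|_2\le2$, so $|s_i|\le2$ for all $i$. Write $X_{ab}=E_{ab}(s)$. For $\phi\in\mathcal{H}$ and $r\ge0$ define
\[
\|\phi\|_{(r)}:=\max\|Y\phi\|,
\]
where $Y$ runs over the products of at most $r$ of the operators $X_{ab}$, the empty product included. In this proof $C$ denotes constants which depend only on $n$ and $r$. We have
\begin{equation}\label{eq:two}
\|X_{ab}\phi\|_{(r)}\le\|\phi\|_{(r+1)},\qquad\|E_{ab}(u)\phi\|_{(r)}\le5^r\|u\|_1\|\phi\|_{(r)} .
\end{equation}
The first inequality is clear, and so is the second for $r=0$. For the inductive step write
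\[
Y'X_{cd}E_{ab}(u)=Y'E_{ab}(u)X_{cd}+Y'[X_{cd},E_{ab}(u)],
\]
and use \eqref{eq:comm} together with $\|su\|_1\le2\|u\|_1$.

Next we show that
\begin{equation}\label{eq:reg}
\|\psi\|_{(r+1)}\le C\|\psi\|_{(r)},\qquad r\ge0 .
\end{equation}
Let $Y$ be a product of $r$ operators $X_{ab}$. Since $s$ is real, $X_{ab}^*=X_{ba}$, and therefore
\begin{equation}\label{eq:energy}
\sum_{a,b}\|X_{ab}Y\psi\|^2=\langle\Omega(s)Y\psi,Y\psi\rangle .
\end{equation}
By the eigenvalue equation,
\[
\Omega(s)Y\psi=\lambda Y\psi-Y\big(\Omega(w)-\Omega(s)\big)\psi+[\Omega(s),Y]\psi .
\]
The first term has norm at most $\|\psi\|_{(r)}$. For the second we have
\[
\Omega(w)-\Omega(s)=\sum_{a,b}\big(X_{ab}E_{ba}(t)+E_{ab}(t)X_{ba}+E_{ab}(t)E_{ba}(t)\big),
\]
so its norm is at most $C\|\psi\|_{(r+1)}$ by \eqref{eq:two}. By \eqref{eq:comm}, the commutator $[\Omega(s),Y]$ is a signed sum of at most $C$ products, each made of $r$ operators $X_{ab}$ and one operator $E_{cd}(s^2)$. As $\|s^2\|_1\le4$, the third term has norm at most $C\|\psi\|_{(r)}$. Hence the left side of \eqref{eq:energy} is at most $C\|\psi\|_{(r+1)}\|\psi\|_{(r)}$. Taking the maximum over $Y$ gives \eqref{eq:reg}. Since $\|\psi\|_{(0)}=1$, it follows that $\|\psi\|_{(n)}\le C$.

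Let $1\le j\le n$, and let $Z$ be $E_{ab}(w^j)$ or $E_{ab}(s^j)$. Then
\[
\|Z\phi\|_{(r)}\le C\|\phi\|_{(r+1)} .
\]
This follows from \eqref{eq:two}, because $E_{ab}(w)=X_{ab}+E_{ab}(t)$, while for $j\ge2$ we have $\|w^j\|_1\le1$ and $\|s^j\|_1\le2^j$. Also $\|w^j-s^j\|_1\le j2^{j-1}\|t\|_1$. Now take a product \eqref{eq:prod} with $u=w$, and change $w$ to $s$ in one factor at a time. Each resulting difference is a product of one operator $E_{ab}(w^j-s^j)$ and at most $k-1$ operators $Z$. Applied to $\psi$, it has norm at most $C\|t\|_1\|\psi\|_{(k-1)}\le C\|t\|_1$. This proves the lemma.
\end{proof}

\subsection{Polynomials}

\begin{proposition}\label{prop:poly}
If $f_1,\dots,f_n$ are polynomials, $x\in\R$ and $W(x)\neq0$, then
\[
|\im a_k(x)|\le C_n\,\delta(x)\big(\delta(x)+\mu(x)\big)^{k-1},\qquad1\le k\le n.
\]
\end{proposition}

\begin{proof}
Let $\zeta_1,\dots,\zeta_m$ be the zeros of $W$. If $m=0$, then all $a_k=0$, so let $m\ge1$. Take $w=w(x)$ and $\psi$ from Lemma \ref{lem:gaudin}. We have $a_1(x)=-\sum w_i$ and $a_1'(x)=\sum w_i^2$. Hence
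\begin{equation}\label{eq:l2}
\|w\|_2^2=\re a_1'(x)+2\sum_i(\im w_i)^2\le\mu(x)^2+2\delta(x)^2 .
\end{equation}
By \eqref{eq:Omega}, $\Omega(w)\psi=\lambda\psi$, where
\begin{equation}\label{eq:lambda}
\lambda=a_1(x)^2+(n-1)a_1'(x)-2a_2(x),\qquad|\lambda|\le(n+2)\mu(x)^2 .
\end{equation}
Let $s=\re w$, so that $\|w-s\|_1=\delta(x)$. Then Lemma \ref{lem:key} applies with $K=(n+2)(\delta(x)+\mu(x))$, which is positive by \eqref{eq:l2}. Since $\langle B_k(s)\psi,\psi\rangle$ is real,
\[
|\im a_k(x)|=|\im\langle B_k(w)\psi,\psi\rangle|\le\big\|\big(B_k(w)-B_k(s)\big)\psi\big\|,
\]
and the proposition follows.
\end{proof}

\subsection{Limits of polynomials}

Suppose that polynomials $p_{j,N}$ converge to $f_j$ locally uniformly as $N\to\infty$. For large $N$ they are linearly independent, and we write $W_N$, $a_{k,N}$, $\delta_N$ and $\mu_N$ for the associated quantities. Then $W_N\to W$ locally uniformly. Also $a_{k,N}\to a_k$ and $\mu_N\to\mu$ locally uniformly away from the zeros of $W$. We call $V$ {\it approximable} if the $p_{j,N}$ can be chosen so that $\delta_N(x_0)\to0$ for some real $x_0$ with $W(x_0)\ne0$.

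\begin{proposition}\label{prop:limit}
If $V$ is approximable, then $V$ is real, and a nonzero real function in $V$ changes sign at most $n-1$ times on any interval which contains no zero of $W$.
\end{proposition}

\begin{proof}
We may assume that $x_0=0$. Let $J$ be a non-degenerate compact interval containing no zero of $W$. In this proof, constants are independent of $N$ and of $x\in J$, and $N$ is large. By Hurwitz' theorem the zeros $\zeta_i$ of $W_N$ stay at a positive distance from $J\cup\{0\}$. Hence $|1-x/\zeta_i|\ge c>0$ for $x\in J$. It follows that $\delta_N(x)\le c^{-2}\delta_N(0)\to0$. Proposition \ref{prop:poly} now shows that each $a_k$ is real on $J$. So $V$ is real.

Put $\varepsilon_N=\delta_N(0)+1/N$, and choose nonzero real numbers $\sigma_i$ with $\sum_i|\sigma_i-1/\zeta_i|\le\varepsilon_N$. Then $|1-x\sigma_i|\ge c/2$ on $J$. Let
\[
w_i(x)=\frac1{x-\zeta_i},\qquad s_i(x)=\frac1{x-1/\sigma_i}.
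\]
Since
\[
w_i(x)-s_i(x)=\frac{\sigma_i-1/\zeta_i}{(1-x/\zeta_i)(1-x\sigma_i)},
\]
we have $\|w(x)-s(x)\|_1\le C\varepsilon_N$ on $J$. Let $\psi$ be the vector given by Lemma \ref{lem:gaudin} for the span of the $p_{j,N}$. By \eqref{eq:l2} and \eqref{eq:lambda}, Lemma \ref{lem:key} applies with a fixed $K$. Therefore
\begin{equation}\label{eq:quasi}
\sum_{k=1}^n\int_J\big\|\big(B_k(s(x))-(-1)^ka_{k,N}(x)\big)\psi\big\|^2dx\le C\varepsilon_N^2 .
\end{equation}

The operators $B_k(s(x))$, $x\in J$, are self-adjoint and commute, so they have a common orthonormal eigenbasis. They are rational in $x$, so this basis consists of eigenvectors for complex $x$ as well. Expand $\psi$ in this basis. By \eqref{eq:quasi}, some basis vector has eigenvalues $(-1)^k\tilde a_{k,N}(x)$ satisfying
\[
\sum_{k=1}^n\int_J|\tilde a_{k,N}-a_{k,N}|^2dx\le C\varepsilon_N^2 .
\]
By Lemma \ref{lem:gaudin}, the real functions $\tilde a_{k,N}$ are the coefficients of a space $\tilde V_N$ of polynomials. The zeros of its Wronskian are the real numbers $1/\sigma_i$, none of which lies in $J$.

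Let $f\in V$ be real and nonzero. Let $\tilde f_N\in\tilde V_N$ have the same initial data as $f$ at an endpoint of $J$. Since $\tilde a_{k,N}\to a_k$ in $L^1(J)$, Gronwall's inequality gives $\tilde f_N\to f$ uniformly on $J$. If $f$ changed sign $n$ times on $J$, then $\tilde f_N$ would have $n$ zeros in $J$ for large $N$. This contradicts Lemma \ref{lem:disc}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We show that $V$ becomes approximable after it is multiplied by a suitable factor.

\subsection{Normalisation}

Multiplying all the $f_j$ by a function $\varphi$ multiplies $W$ by $\varphi^n$ and leaves the quotients $f_j/f_1$ unchanged. The common zeros of the $f_j$ are zeros of $W$, so they are real. We remove them by dividing by a real entire function. It is enough to prove the theorem for the resulting space. After a real translation, which preserves $\mathcal{M}_1$, we may also assume that $W(0)\ne0$.

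Put $u_j=e^{-h_jz}f_j$, so that $u_j/u_1\in\mathcal{M}_1$. Every zero of $u_1$ is a pole of the same order of some $u_j/u_1$. Hence $N(r,1/u_1)=o(r)$ and $n(r,1/u_1)=o(r)$. After multiplication by a zero-free entire function we may assume that
\[
u_1(z)=z^l\prod_b(1-z/b)e^{z/b},
\]
where $b$ runs over the nonzero zeros of $u_1$. For large $R$ put $c_R=\sum_{|b|\le16R}1/b$, and note that $c_R=O(\log R)$. For $|z|\le16R$ we have
\[
\log|e^{-c_Rz}u_1(z)|\le l\log(16R)+\sum_{|b|\le16R}\log\Big(1+\frac{16R}{|b|}\Big)+\sum_{|b|>16R}\frac{(16R)^2}{2|b|^2}=o(R).
\]
Let $U_j=e^{-c_Rz}u_j$. Since $m(16R,u_j/u_1)=o(R)$, we get $m(16R,U_j)=o(R)$. By the Poisson-Jensen formula there are integers $\eta=\eta(R)$ with $\eta\to\infty$ and $\eta=o(R)$ such that
\begin{equation}\label{eq:U}
|U_j(z)|\le e^{\eta}\qquad\text{for }|z|\le8R,\ 1\le j\le n .
\end{equation}
For the rest of this section, constants are independent of $R$.

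\subsection{A lower bound for the Wronskian}

Put $h=\sum_jh_j$ and
\[
F:=\det\big((d/dz+h_j)^{k-1}U_j\big)=e^{-(nc_R+h)z}W .
\]
Then $F$ has only real zeros and $F(0)=W(0)$. By \eqref{eq:U} and Cauchy's estimates, $|F|\le e^{C\eta}$ on $|z|\le4R$. By Jensen's formula, $F$ has at most $C\eta$ zeros $x_i$ in $|z|\le2R$. Write
\[
F(z)=Z(z)\prod_i(1-z/x_i).
\]
The product has modulus at least $1$ on $|z|=4R$, so $|Z|\le e^{C\eta}$ on $|z|\le4R$. The function $Z$ has no zeros in $|z|\le2R$, and $Z(0)=W(0)$. Harnack's inequality therefore gives $|Z|\ge e^{-C\eta}$ on $|z|\le R$. Since the $x_i$ are real, $|1-re^{i\theta}/x_i|\ge|\sin\theta|$. Thus, for every sufficiently large constant $C_1$,
\begin{equation}\label{eq:lower}
|F(re^{i\theta})|\ge\big(e^{-1}|\sin\theta|\big)^{C_1\eta},\qquad r\le R .
\end{equation}

\subsection{Taylor polynomials}

For an integer $N\ge2$, let $Q_j$ be the sum of the terms of degree less than $N+n$ in the Taylor series of $U_j$ at $0$. Put
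\[
G:=\det\big((d/dz+h_j)^{k-1}Q_j\big).
\]
This is a polynomial of degree at most $n(N+n)$. By \eqref{eq:U}, $|Q_j|\le2e^\eta$ on $|z|\le4R$. Hence $|G|\le e^{C\eta}$ on $|z|\le3R$, with $C$ independent of $N$. The difference $F-G$ vanishes at $0$ to order at least $N$. So the Schwarz lemma gives
\begin{equation}\label{eq:upper}
|F(z)-G(z)|\le e^{C_1\eta}\Big(\frac{|z|}{3R}\Big)^N,\qquad|z|\le3R ,
\end{equation}
for every sufficiently large $C_1$, independent of $N$. Fix a positive integer $C_1$ for which \eqref{eq:lower} and \eqref{eq:upper} hold, and take $N=2C_1\eta$.

Let $\zeta=re^{i\theta}$ be a zero of $G$. It is not $0$, because $G(0)=W(0)$. If $r\le R$, then \eqref{eq:lower} and \eqref{eq:upper} yield
\[
|\sin\theta|\le e^2\Big(\frac r{3R}\Big)^2\le\frac rR .
\]
So $|\im(1/\zeta)|=|\sin\theta|/r\le1/R$. The same bound is trivial if $r>R$. Consequently
\begin{equation}\label{eq:Asum}
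\sum_{G(\zeta)=0}\Big|\im\frac1\zeta\Big|\le\frac{n(N+n)}R\longrightarrow0\qquad(R\to\infty).
\end{equation}
Furthermore,
\[
-\sum_{G(\zeta)=0}\frac1\zeta=\frac{G'(0)}{G(0)}=\frac{F'(0)}{F(0)}=\frac{W'(0)}{W(0)}-nc_R-h .
\]
By \eqref{eq:Asum}, $\im c_R$ tends to $\gamma:=\frac1n\im\big(W'(0)/W(0)\big)$.

\subsection{Completion of the proof}

Put $\kappa_j=h_j+\re c_R$, a real number. As $R\to\infty$,
\[
e^{\kappa_jz}U_j=e^{-i(\im c_R)z}f_j\longrightarrow e^{-i\gamma z}f_j
\]
locally uniformly. On a fixed disc $|z|\le\rho$, \eqref{eq:U} gives
\[
|e^{\kappa_jz}(U_j-Q_j)|\le R^{O(1)}e^{\eta}\Big(\frac{\rho}{8R}\Big)^N\longrightarrow0,
\]
because $N\ge2\eta\to\infty$. So the functions $e^{\kappa_jz}Q_j$ converge locally uniformly to $e^{-i\gamma z}f_j$. Their Wronskian is $e^{(\kappa_1+\dots+\kappa_n)z}G$.

It remains to replace the exponentials by polynomials. Fix $R$. The Wronskian of the polynomials $(1+\kappa_jz/M)^MQ_j$ has the form
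\[
G_M(z)\prod_{j=1}^n(1+\kappa_jz/M)^{M-n+1}.
\]
Here $G_M$ is a polynomial whose degree is bounded independently of $M$, and $G_M\to G$ as $M\to\infty$. The zeros of the product are real, and those of $G_M$ tend to the zeros of $G$ or to infinity. So the sum $\sum|\im(1/\zeta)|$ for this Wronskian tends to the sum in \eqref{eq:Asum}. Choosing $M=M(R)$ large enough and letting $R\to\infty$, we conclude that $e^{-i\gamma z}V$ is approximable. The theorem follows from Proposition \ref{prop:limit}.

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

\subsection{The approximating polynomials}

Let $f$ be as in \eqref{eq:classL}. Define
\[
p_N(z)=cz^lr_N(z)\prod_{k\le N}(1-z/b_k).
\]
Here $r_N=(1-\alpha z^2/M)^M(1+\beta_Nz/M)^M$ and $\beta_N=\beta+\sum_{k\le N}\re(1/b_k)$, and $M$ is so large that $|r_Ne^{\alpha z^2-\beta_Nz}-1|\le1/N$ on $|z|\le N$. Then $r_N$ has only real zeros, and $p_N\to f$ locally uniformly.

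Let $f^\flat$ and $p_N^\flat$ be obtained from $f$ and $p_N$ by replacing each $b_k$ in the upper half-plane by $\bar b_k$. These functions have no zeros in the upper half-plane, and $p_N^\flat\to f^\flat$ locally uniformly. The quotients $f/f^\flat$ and $p_N/p_N^\flat$ are Blaschke products in that half-plane.

The function $\varphi_N=(p_N^\flat)'/p_N^\flat$ has non-positive imaginary part in the upper half-plane, and $\varphi_N(i)$ is bounded. By Carath\'eodory's inequality, $|\varphi_N(z)|\le C|z+i|^2/\im z$. Fix $d>0$. Applying Cauchy's estimates to $\varphi_N$ and to $p_N/p_N^\flat$, and then Leibniz' rule, we obtain
\begin{equation}\label{eq:der}
|p_N^{(k)}(z)/p_N^\flat(z)|\le C|z+i|^{2k},\qquad\im z\ge d,\ 0\le k<n,
\end{equation}
with $C$ independent of $N$.

Apply this construction to each $f_j$, and let $W_N$ be the Wronskian of the resulting polynomials $p_{j,N}$. Put
\[
\Phi_N=\frac{W_N}{(z+i)^{n(n-1)}\prod_jp^\flat_{j,N}},\qquad\Phi=\frac{W}{(z+i)^{n(n-1)}\prod_jf_j^\flat}.
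\]
Then $\Phi_N\to\Phi$ locally uniformly in the upper half-plane. By \eqref{eq:der}, these functions are uniformly bounded on $\{\im z\ge d\}$, so Lemma \ref{lem:half} applies to them. The number $\sigma$ is zero for the rational functions $\Phi_N$. Since the $f_j/f_j^\flat$ are Blaschke products, the same lemma shows that $\tau_+$ exists and equals the number $\sigma$ belonging to $\Phi$. The class $\mathcal{L}$ is invariant under $f\mapsto f^*$, so the same holds in the lower half-plane.

\subsection{The distant zeros of $W_N$}

Fix $z_0$ with $\im z_0>d$ and $W(z_0)\ne0$. By Fatou's lemma,
\[
\limsup_{N\to\infty}\int\log|\Phi_N|\,d\omega_{z_0}\le\int\log|\Phi|\,d\omega_{z_0}.
\]
Hence Lemma \ref{lem:half} gives
\[
\limsup_{N\to\infty}\sum_{W_N(\zeta)=0}\Gamma(z_0,\zeta)\le\sum_{W(\zeta)=0}\Gamma(z_0,\zeta)+\tau_+(\im z_0-d),
\]
and the sum on the right is finite. Below, $R$ is always such that $W$ has no zeros on $|z|=R$. By Hurwitz' theorem, the part of the left sum with $|\zeta|<R$ converges to the corresponding part of the right sum. Also
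\[
\Gamma(z_0,\zeta)=(2+o(1))(\im z_0-d)\frac{(\im\zeta-d)^+}{|\zeta|^2}\qquad(\zeta\to\infty).
\]
Adding the analogous estimate for the lower half-plane, we obtain
\begin{equation}\label{eq:tail}
\limsup_{R\to\infty}\,\limsup_{N\to\infty}\sum_{\substack{W_N(\zeta)=0\\|\zeta|>R}}\frac{(|\im\zeta|-d)^+}{|\zeta|^2}\le\tau\qquad\text{for every }d>0 .
\end{equation}

\subsection{Completion of the proof}

Fix a real $x$ with $W(x)\ne0$. For a zero $\zeta$ of $W_N$ put $w_\zeta=1/(x-\zeta)$, so that $|\im w_\zeta|=|\im\zeta|\,|w_\zeta|^2$. We first show that $S_N:=\sum_\zeta|w_\zeta|^2$ is bounded. By the equality in \eqref{eq:l2},
\[
S_N=\re a_{1,N}'(x)+2\sum_\zeta(\im w_\zeta)^2 .
\]
Fix a large $R\ge|x|+4$, and split the last sum into three parts.
\begin{itemize}
\item The zeros with $|\zeta|\le R$ contribute a bounded amount, by Hurwitz' theorem.
\item For the zeros with $|\zeta|>R$ and $|\im\zeta|\ge2$, the sum of the $|\im w_\zeta|$ is bounded, by \eqref{eq:tail} with $d=1$. So is the sum of their squares.
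\item The remaining zeros satisfy $|\im w_\zeta|\le2|w_\zeta|^2\le|w_\zeta|/2$.
\end{itemize}
Thus $S_N\le C+S_N/2$, and $S_N\le2C$ for large $N$.

For every $d>0$ and every $R$ we now have
\[
\delta_N(x)\le\sum_{|\zeta|\le R}|\im w_\zeta|+\sum_{|\zeta|>R}(|\im\zeta|-d)^+|w_\zeta|^2+2Cd .
\]
By \eqref{eq:tail}, $\delta_N(x)$ is bounded. Hurwitz' theorem then gives $\delta(x)<\infty$, that is, $W\in\mathcal{A}$. Letting $N\to\infty$, then $R\to\infty$ and finally $d\to0$, we get
\[
\limsup_{N\to\infty}\delta_N(x)\le\delta(x)+\tau .
\]
Inequality \eqref{eq:ineq} follows from Proposition \ref{prop:poly} by passing to the limit. If $\tau=0$ and $W$ has only real zeros, then $V$ is approximable, and Proposition \ref{prop:limit} completes the proof.

\section{Proof of Corollaries \ref{cor:crit}, \ref{cor:ode} and \ref{cor:gauss}}\label{sec:cor}

\subsection{Proof of Corollary \ref{cor:crit}}

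Write $F=f_2/f_1$, where $f_1$ and $f_2$ are entire without common zeros. The zeros of $W(f_1,f_2)$ are the critical points of $F$. By Theorem \ref{thm:main} with $h_1=h_2=0$, some space $e^gV$ has a real basis $v_1,v_2$. Then $v_2/v_1=\ell\circ F$ for a M\"obius transformation $\ell$. On an open interval free of critical points, every zero of a non-trivial real combination of $v_1$ and $v_2$ is simple, and so is a change of sign. There is therefore at most one such zero. This means that $v_2/v_1$ is injective on the interval.

\subsection{Proof of Corollary \ref{cor:ode}}

Let $f_j=e^{h_jz}u_j$. Then $L=L_V$. The zeros of $W$ are poles of $a_1$, so they are real. We have $e^{-(h_j-h_1)z}f_j/f_1\in\mathcal{M}_1$, and Theorem \ref{thm:main} gives an entire $g$ with $e^{g^*}V^*=e^gV$. Taking Wronskians, we see that $e^{n(g-g^*)}$ is a constant multiple of $W^*/W$. This quotient lies in $\mathcal{M}_1$, because $e^{-(h_1+\dots+h_n)z}W$ does and the $h_j$ are real. A zero-free entire function in $\mathcal{M}_1$ is constant. Hence $V^*=V$, and the $a_k$ are real.

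\subsection{Proof of Corollary \ref{cor:gauss}}

We first show that $\tau=0$. Let $f$ be as in \eqref{eq:classL}. Then
\[
\frac{f'(z)}{f(z)}=-2\alpha z+\frac lz+\text{const}+\sum_k\Big(\frac1{z-b_k}+\frac1{b_k}\Big).
\]
Let $z=iy$, where $y\to+\infty$ and $iy$ stays at distance at least $1$ from the $b_k$. We split the zeros into two groups.

If $|\im b_k|\le|b_k|/2$, then $|iy-b_k|\ge\frac12\max(y,|b_k|)$. Since $\sum|b_k|^{-2}<\infty$, dominated convergence shows that these zeros contribute $o(y)$ to the series and to each of its derivatives.

The other zeros satisfy $\sum1/|b_k|<\infty$. Only $o(y)$ of them lie in $|z|\le2y$, so they also contribute $o(y)$. The convergence of $\sum1/|b_k|$ shows, moreover, that the excluded values of $y$ form a set of finite logarithmic measure.

It follows that $f^{(k)}(iy)/f(iy)=(-2i\alpha y)^k+o(y^k)$. Hence
\[
\frac{W}{f_1\cdots f_n}(iy)=\Big(\prod_{j<k}(\alpha_k-\alpha_j)+o(1)\Big)(-2iy)^{n(n-1)/2},
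\]
where $\alpha_j$ is the exponent belonging to $f_j$. So $\tau_+=0$, and in the same way $\tau_-=0$.

Suppose now that $W$ has only real zeros. By Theorem \ref{thm:A}, $V$ is real, so each $f_j^*$ is a linear combination of $f_1,\dots,f_n$. We have $f_j=v_je^{-\alpha_jz^2}$, where $v_j$ has genus at most one and so $T(r,v_j)=o(r^2)$. Lemma \ref{lem:borel} shows that $f_j^*$ is a constant multiple of $f_j$. Then every $f_j$ is a constant multiple of a real function, contrary to the assumption.

\end{document}
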